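\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathbb D}
\newcommand{\Ds}{\mathbb D^*}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\En}{\mathcal D}
\newcommand{\Pk}{\mathsf P}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\title{Conformal welding of supercritical multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
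\begin{document}
\maketitle

\begin{abstract}
Astala, Jones, Kupiainen and Saksman showed that the exponential of the free
field on the circle, at inverse temperature \(\beta<\sqrt2\), is the conformal
welding of a unique Jordan curve. They asked what happens in the spin glass
phase \(\beta>\sqrt2\). There the measure is purely atomic, so no Jordan curve
can solve the welding problem. We prove that for every \(\beta>\sqrt2\) the
measure nevertheless determines a unique curve, which consists of a Jordan
curve with one bubble attached at each atom. Its exterior is a H\"older domain,
and it is the uniform limit of the analytic Jordan curves welded by the Poisson
integrals of the measure. The main step is a statement about arbitrary curves:
the welding of any Jordan curve, composed with a stable subordinator, is almost
surely weldable in this sense. The critical chaos, on which the atoms are
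placed, is welded by a mean-value inequality along a holomorphic disc of
twisted gluings, whose boundary is described by SLE\(_4\).
\end{abstract}

\noindent\textbf{MSC 2020:} 30C62, 60G57, 60J67, 60G52.\\
\noindent\textbf{Keywords:} conformal welding, Gaussian multiplicative chaos,
glassy phase, stable subordinator, Beltrami equation, removability.

\begingroup\small\tableofcontents\endgroup

\section{Introduction}

Conformal welding turns a probability measure on the circle into a curve in the
plane. One glues the unit disc \(\D\) to its exterior \(\Ds\), matching the
measure on the first boundary with arc length on the second, and looks for a
conformal embedding of the result. This paper solves that problem for
supercritical Gaussian multiplicative chaos. The measure is purely atomic, and
each atom opens a loop in the curve. We show that the curve exists, that it is
unique, and that it is a limit of ordinary welding curves
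(Theorem~\ref{thm:main}).

The measures are the following. Write \(\T=\mathbb R/\mathbb Z\) and
\(e(z)=e^{2\pi iz}\), and let \(X\) be the Gaussian field on \(\T\) with
covariance \(-\log|e(x)-e(y)|\). For \(\beta<\sqrt2\) the chaos
\(e^{\beta X}dx\) is a measure without atoms. At \(\beta=\sqrt2\) a different
renormalization gives the critical chaos \(\nu_{\rm c}\), which also has full
support and no atoms \cite{DRSV,Powell}. For \(\beta>\sqrt2\) the renormalized
measures of log-correlated fields converge only in law, to a Poisson sum of
point masses with stable weights placed on the critical chaos \cite{MRV,BH}.
Accordingly, for a finite measure \(\nu_0\) on \(\T\) and \(0<\alpha<1\), we
call
\begin{equation}\label{eq:sub}
 \nu=\frac{\sum_im_i\delta_{x_i}}{\sum_im_i},\qquad
 (x_i,m_i)_i\ \text{ Poisson with intensity }\ \nu_0(dx)\,\alpha m^{-1-\alpha}dm,
\end{equation}
the \emph{\(\alpha\)-subordination} of \(\nu_0\). Its law does not change when
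\(\nu_0\) is multiplied by a constant. The normalized \emph{supercritical
chaos} \(\nu_\beta\) is the \((\sqrt2/\beta)\)-subordination of
\(\nu_{\rm c}\), sampled conditionally on \(\nu_{\rm c}\).

Astala, Jones, Kupiainen and Saksman \cite{AJKS} proved that for
\(\beta<\sqrt2\) the welding exists, is unique, and has a H\"older continuous
Riemann map. In their introduction they raise the problem of understanding the
critical case and the ``spin glass phase'' \(\beta>\sqrt2\). In the latter they
expect the circle map to be discontinuous and no welding to exist. This is
correct if a welding must be a Jordan curve. A jump of the circle map asks that
the two ends of an arc of \(\partial\Ds\) be sent to one point, and the arc
must then bound a new disc. We build this into the definition.

\begin{definition}\label{def:weld}
Let \(\nu\) be a probability measure on \(\T\) with full support and no atom at
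\(0\). Let \(h:\mathbb R\to\mathbb R\) be its distribution function, with
\(h(0)=0\) and \(h(x+1)=h(x)+1\), and let \(x_i\) be its atoms. Take
\(\overline\D\), \(\overline{\Ds}\) and one more closed disc
\(\overline\D_i\) for each atom, and identify
\begin{align*}
 e(x)\in\partial\D\quad&\text{with}\quad e(h(x))\ \text{and}\ e(h(x-))\in\partial\Ds,\\
 e(s)\in\partial\D_i\quad&\text{with}\quad e\bigl(h(x_i-)+s\,\nu\{x_i\}\bigr)\in\partial\Ds
 \qquad(0\le s\le1).
\end{align*}
A \emph{welding} of \(\nu\) is a family of continuous maps \(f,g,b_i\) from
these discs to \(\Ch\), conformal in the interiors, with \(g(w)=w+O(1/w)\) at
\(\infty\). Their images must cover \(\Ch\), and two points must have the same
image exactly when they are identified. The \emph{welding curve} is
\(\Gamma=g(S^1)\), and the sets \(b_i(\overline\D_i)\) are its \emph{bubbles}.
\end{definition}

Without atoms this is the classical notion. We say that \(g\) is H\"older if it
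is H\"older continuous on \(\{1\le|w|\le2\}\). We write \(\Pk_r\) for the
Poisson kernel on \(\T\). The measure \(\nu*\Pk_r\) has a positive analytic
density, so it has a unique welding, by an analytic Jordan curve.

\begin{theorem}[Welding in the spin glass phase]\label{thm:main}
For every \(\beta>\sqrt2\) the following hold almost surely.
\begin{enumerate}
\item The measure \(\nu_\beta\) has exactly one welding \((f,g,(b_i))\). The
map \(g\) is H\"older. The curve \(\Gamma\) is conformally removable and has
upper Minkowski dimension less than two.
\item The curve \(\Gamma\) is the union of the Jordan curve \(f(S^1)\) and the
Jordan curves \(b_i(S^1)\). The bubbles are disjoint, and the \(i\)-th meets
\(f(S^1)\) only at \(f(e(x_i))\). These points are dense in \(f(S^1)\), and
they are the only multiple points of \(\Gamma\).
\item If \((f_r,g_r)\) is the welding of \(\nu_\beta*\Pk_r\), then
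\(g_r\to g\) uniformly on \(S^1\) as \(r\uparrow1\).
\end{enumerate}
\end{theorem}

Part (iii) shows that the way in which Definition~\ref{def:weld} fills the
loops is the one selected by classical weldings. Seen from infinity, the
boundary of the \(i\)-th bubble has harmonic measure \(\nu_\beta\{x_i\}\).
These numbers have the Poisson--Dirichlet law with parameters
\((\sqrt2/\beta,0)\), and \(f(S^1)\) has harmonic measure zero. So the freezing
transition changes the topology of the curve, while existence, uniqueness and
H\"older regularity all persist.

The second theorem is the main step. A composition of two welding
homeomorphisms need not be a welding. Composition with a stable subordinator,
however, preserves weldability almost surely, with no regularity assumption on
the curve.

\begin{theorem}[Subordination of an arbitrary curve]\label{thm:sub}
Let \(\nu_0\) be a probability measure on \(\T\) with full support and no
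atoms, which has a welding \((f_0,g_0)\). Let \(0<\alpha<1\). Almost surely the
\(\alpha\)-subordination of \(\nu_0\) has a welding \((f,g,(b_i))\). If \(g_0\)
is H\"older, then so is \(g\).
\end{theorem}

The proof works in the plane of the given curve. We extend the subordinator to
a locally quasiconformal map from \(\Ds\) onto the union of \(\Ds\) and all the
discs \(\D_i\) (Lemma~\ref{lem:ext}). Its dilatation is at most a constant
times \(Y+1/Y\), where \(Y\) is a linear statistic of the atoms. We then show
that every point of the curve is surrounded by many annuli on which the
dilatation has bounded mean (Lemma~\ref{lem:annuli}). The only information used
about the curve is Koebe's theorem.

To apply Theorem~\ref{thm:sub} we need a H\"older welding of \(\nu_{\rm c}\)
(Proposition~\ref{prop:crit}). We obtain it from the gluing of two independent
critical measures, which is SLE\(_4\) \cite{HP}. Insert an annulus between the
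two discs and rotate one of them. The modulus and the angle form a holomorphic
parameter \(\zeta\in\D\), and the welding with arc length sits at \(\zeta=0\).
The logarithm of the distance between two points of the seam is subharmonic in
\(\zeta\). Hence bounds for a set of angles of positive measure pass to the
centre.

The same theorem covers the other standard atomic chaos.

\begin{corollary}\label{cor:dual}
Let \(0<\beta<\sqrt2\) and \(0<\alpha<1\). The conclusions of
Theorem~\ref{thm:main} hold for the \(\alpha\)-subordination of
\(e^{\beta X}dx\). For \(\alpha=\beta^2/2\) this is the dual chaos of
\cite{BJRV}.
\end{corollary}

Earlier work on random weldings concerns measures without atoms, or gluings in
which both sides are Liouville surfaces. Tecu \cite{Tecu} extended \cite{AJKS}
to a critical model built from a vaguelet expansion of the field; we do not use
his result. Kupiainen, McAuley and Saksman \cite{KMS} and Binder and Kojar
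\cite{BK} treated two independent subcritical measures by methods close to
those of \cite{AJKS}. Sheffield \cite{Sheffield} and Holden and Powell
\cite{HP} identified the interface as SLE when the two parameters agree.
Boundaries decorated by a Poisson family of loops appear in \cite{DMS} as
forested lines, which are glued to other Liouville surfaces. We know of no
earlier welding theorem for supercritical chaos.

Several of our techniques come from elsewhere. The scheme of solving a
degenerate Beltrami equation by Lehto's method, and then applying the
removability theorem of Jones and Smirnov \cite{JS}, is that of \cite{AJKS}.
Our extension is a variant of the one of Beurling and Ahlfors. The packing
bound in Lemma~\ref{lem:annuli} is a form of Baernstein's theorem that the
logarithm of a zero-free univalent function has bounded mean oscillation
\cite{Baernstein}. Subharmonicity in a rotation parameter goes back to Herman
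\cite{Herman}, and gluing along a complexified twist is Arnold's construction
of complex rotation numbers \cite{BG}. Mean values over rotations along
holomorphic discs of weldings are used by Cho, Healey and Yum \cite{CHY} to
compute relative entropies of SLE weldings.

\begin{remark}[Scope of the claims]
We take \eqref{eq:sub} as the definition of \(\nu_\beta\).
Theorem~\ref{thm:main}(iii) concerns smoothing of the measure. We do not claim
convergence of the curves obtained by smoothing the field before exponentiating
it. The H\"older exponent is not computed, and the gluing of two supercritical
measures to each other is not treated. Theorem~\ref{thm:sub} uses only
classical function theory. The results quoted about SLE enter only through
Proposition~\ref{prop:crit}.
\end{remark}

Section~\ref{sec:prelim} collects the analytic tools, and
Section~\ref{sec:twist} welds the critical chaos. Sections~\ref{sec:ext}
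and~\ref{sec:sub} prove Theorem~\ref{thm:sub} and can be read without
Section~\ref{sec:twist}. Section~\ref{sec:limit} proves uniqueness and
convergence, and deduces Theorem~\ref{thm:main}. Appendix~\ref{app:sle}
contains the regularity of SLE\(_4\) in its quantum length.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Symbol & Meaning & Where\\
\midrule
\(h_r\); \(L\) & smoothed distribution function; continuous inverse & \S\S\ref{sec:prelim}, \ref{sec:ext}\\
\(\En(u)\) & Dirichlet energy \(\int|\nabla u|^2\) & \S\ref{sec:prelim}\\
\(\mathcal X_\zeta\), \(F_\zeta\) & twisted gluing and its uniformization & \S\ref{sec:twist}\\
\(S\), \(J_i\), \(R\) & subordinator, its gaps, its closed range & \S\ref{sec:ext}\\
\(\mathcal N\), \(\Psi\) & exterior disc with bubbles; extension of \(S\) & \S\ref{sec:ext}\\
\(Q\), \(w_k(Q)\) & Whitney box; its weight in the \(k\)-th annulus & \S\ref{sec:sub}\\
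\bottomrule
\end{tabular}
\caption{Notation.}
\end{table}

\section{Energy and Poisson smoothing}\label{sec:prelim}

The letters \(C,c\) denote positive constants that may change from line to
line. The modulus of \(\{r<|w|<r'\}\) is \(\log(r'/r)\). Besides Koebe's
theorems we use the following classical facts \cite{Pommerenke,LV}.
\begin{enumerate}
\item[(E1)] If \(g(w)=w+O(1/w)\) is univalent on \(\Ds\), then
\(|g(w)|\le2|w|\), and the omitted set lies in \(\{|w|\le2\}\).
\item[(E2)] Let \(E\subset\{|w|\le2\}\) be a continuum, and let \(u\) be a
continuous function of finite energy with \(u\ge1\) on \(E\) and \(u\le0\) on
\(\{|w|\ge4\}\). Then \(\diam E\le Ce^{-2\pi/\En(u)}\).
\item[(E3)] Suppose that two continua have spherical diameters bounded below
and distance tending to zero. Then the least energy of a function equal to
\(0\) on one and \(1\) on the other tends to infinity. In particular, rings
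separating them have modulus tending to zero.
\item[(E4)] If a ring of modulus \(M\) separates \(E\) from a continuum of
spherical diameter at least \(d\), then \(E\) has spherical diameter at most
\(C_de^{-M}\).
\end{enumerate}

We call a function on a compact interval, or on \(\T\), \emph{regular} if it is
H\"older continuous and has finite \(p\)-variation for some \(p<2\). A family
is \emph{uniformly regular} if the exponents and the bounds can be chosen
uniformly. For a distribution function \(h\) as in Definition~\ref{def:weld},
put \(h_r=h*\Pk_r\), and let \(L\) be the continuous nondecreasing inverse of
\(h\). Then \(h_r\) lifts an analytic diffeomorphism of \(\T\), and
\(h_r^{-1}\to L\) uniformly as \(r\uparrow1\).

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item Regular functions on \(\T\) belong to \(H^{1/2}\). A uniformly regular
sequence that converges uniformly converges in \(H^{1/2}\).
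\item Let \(a\) be regular on \(\T\), with \(a\circ h\) continuous. The
functions \(a_r=((a\circ h)*\Pk_r)\circ h_r^{-1}\) are uniformly regular and
converge uniformly to \(a\circ h\circ L\). If \(h\) is continuous, this limit
is \(a\).
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Finite \(p\)-variation gives \(\int|a(x+\delta)-a(x)|^pdx\le C\delta\). If
\(c\) is a H\"older exponent, then
\(\int|a(x+\delta)-a(x)|^2dx\le C\delta^{1+c(2-p)}\). Divide by \(\delta^2\),
integrate in \(\delta\), and use dominated convergence.

(ii) The \(p\)-variation norm is convex and invariant under reparametrization,
so it does not increase under convolution. For \(x<y\le x+1\), Jensen's
inequality bounds the increment of \((a\circ h)*\Pk_r\) between \(x\) and \(y\)
by
\[
 C\int\Pk_r(v)\bigl(h(y-v)-h(x-v)\bigr)^cdv\le C\bigl(h_r(y)-h_r(x)\bigr)^c .
\]
The convergence follows from \(h_r^{-1}\to L\).
\end{proof}

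For a function \(u\) on \(\overline\D\) or \(\overline{\Ds}\) we write
\(u^{(r)}(z)=\int\Pk_r(v)\,u(e(-v)z)\,dv\). This is an average of rotations, so
\(\En(u^{(r)})\le\En(u)\).

\section{Averaging over the twist and the critical chaos}\label{sec:twist}

We first give a local criterion for the existence of a H\"older welding. Let
\(\ell\) be an increasing homeomorphism between open intervals, and let
\(\eta\) be a curve defined near \(\xi_0=\ell(x_0)\). A \emph{chart} for
\(\ell\) along \(\eta\) at \(\xi_0\) is a continuous injection \(k\) of a
closed upper half-disc centred at \(x_0\) into \(\mathbb C\), conformal or
anticonformal inside, with \(k=\eta\circ\ell\) on the diameter.

\begin{definition}
The map \(\ell\) is \emph{twistable} at \(x_0\) if there are a second map
\(\ell_2\) of the same kind and a set \(\Theta\subset\mathbb R\) of positive
measure with the following property. For each \(\theta\in\Theta\) there is a
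regular curve along which both \(\ell\) and \(\ell_2+\theta\) have charts at
\(\ell(x_0)\).
\end{definition}

The curve may depend on \(\theta\), but \(\ell_2\) may not. The notion is
unchanged by increasing affine maps of the target and by increasing analytic
changes of the variable \(x\).

Next we describe the holomorphic disc. Let \(\varphi,\psi\) lift increasing
analytic diffeomorphisms of \(\T\). For \(0<|\zeta|<1\), let
\(\mathcal X_\zeta\) be the sphere made of \(\overline\D\), the annulus
\(\{1\le|w|\le1/|\zeta|\}\) and \(\overline{\Ds}\), where
\[
 e(x)\in\partial\D\ \text{ is glued to }\ w=e(\varphi(x)),\qquad
 e(x)\in\partial\Ds\ \text{ is glued to }\ w=e(\psi(x))/\zeta .
\]
For \(\zeta=0\) we glue only \(\overline\D\) and \(\{|w|\ge1\}\cup\{\infty\}\).
Let \(F_\zeta:\mathcal X_\zeta\to\Ch\) be the conformal isomorphism with
\(F_\zeta(z)=1/z+O(z)\) on \(\D\). By (E1), \(|F_\zeta|\le2\) off \(\D\), and
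\(|F_\zeta|\ge4\) only on \(\{|z|\le\frac12\}\subset\D\). For a closed arc
\(A\subset\T\) put \(d_\zeta(A)=\diam F_\zeta(\{w=e(\xi):\xi\in A\})\).

\begin{lemma}[Mean-value inequality]\label{lem:mean}
For \(0<\rho<1\),
\[
 \log\frac{d_0(A)}4\le\int_0^1\log\frac{d_{\rho e(-\theta)}(A)}4\,d\theta ,
\]
and the integrand is nonpositive.
\end{lemma}
\begin{proof}
Fix \(\zeta_0\ne0\). For \(\zeta\) near \(\zeta_0\) put
\(\lambda=\log(\zeta_0/\zeta)/\log(1/|\zeta_0|)\). The map equal to
\(w|w|^\lambda\) on the annulus and to the identity on the two discs is
quasiconformal from \(\mathcal X_{\zeta_0}\) to \(\mathcal X_\zeta\). Its
Beltrami coefficient \(\frac{\lambda}{2+\lambda}\frac w{\bar w}\) is
holomorphic in \(\zeta\). By the Ahlfors--Bers theorem \cite{AB},
\(F_\zeta(z)\) is holomorphic in \(\zeta\ne0\) for each \(z\in\partial\D\).

As \(\zeta\to0\), every subsequential limit of \(F_\zeta\) is meromorphic on
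\(\mathcal X_0\setminus\{w=\infty\}\), is bounded near \(w=\infty\), and has
the same normalization at its only pole. It therefore equals \(F_0\). So
\(F_\zeta(z)-F_\zeta(z')\) is holomorphic on \(\D\) and bounded by \(4\), for
\(z,z'\in\partial\D\). Apply the sub-mean-value inequality to its logarithmic
modulus and take the supremum over the arc.
\end{proof}

\begin{proposition}\label{prop:twist}
Let \(\varphi\) be the distribution function of a probability measure on \(\T\)
with full support and no atoms. If \(\varphi\) is twistable at every point,
then the measure has a welding \((f_0,g_0)\) with \(g_0\) H\"older.
\end{proposition}
\begin{proof}
\emph{Step 1 (test functions).} Fix \(\xi_0\) and the corresponding \(\ell_2\)
and \(\Theta\). Restrict \(\Theta\) to a short interval and \(\ell_2\) to a
short interval that still contains the centres of the charts. We may then
extend \(\ell_2\) to a lift \(\psi\) of a circle homeomorphism.

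Let \(\theta\in\Theta\), with curve \(\eta\) and charts \(k_1,k_2\) on small
half-discs. Regard these half-discs as subsets of
\(\{\frac12<|z|\le1\}\) and \(\overline{\Ds}\), through \(x+iy\mapsto e(x\pm iy)\).
Choose \(\delta>0\) so small that the preimages of \(B(\eta(\xi_0),2\delta)\)
under both charts lie in small neighbourhoods of the centres. Let \(\chi\) be a
Lipschitz function supported in this ball. Put \(u_j=\chi\circ k_j\) and
\(a=\chi\circ\eta\), each extended by zero. Then \(a\) is regular on \(\T\),
and
\begin{equation}\label{eq:test}
 u_1(e(x))=a(\varphi(x)),\qquad u_2(e(x))=a(\psi(x)+\theta),\qquad
 \En(u_1)+\En(u_2)\le2\En(\chi).
\end{equation}
If \(A\) is a short arc close to \(\xi_0\), then \(\eta(A)\) lies in a disc of
radius \(C_\theta|A|^{c_\theta}\). We can take \(\chi=1\) on this disc, with
\(\En(\chi)=2\pi/\log(\delta/(C_\theta|A|^{c_\theta}))\).

\emph{Step 2 (bounds near the boundary of the parameter disc).} Form
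\(\mathcal X_\zeta\) with the diffeomorphisms \(\varphi_r=\varphi*\Pk_r\) and
\(\psi_r=\psi*\Pk_r\), and write \(F^r_\zeta\), \(d^r_\zeta\). Take
\(\zeta=\rho e(-\theta)\). Define \(u\) to be \(u_1^{(r)}\) on \(\overline\D\),
\(u_2^{(r)}\) on \(\overline{\Ds}\), and the harmonic interpolation on the
annulus. By \eqref{eq:test} and Lemma~\ref{lem:reg}, its values on both
boundary circles of the annulus, as functions of \(\arg w/2\pi\), converge to
\(a\) uniformly and in \(H^{1/2}\) as \(r\uparrow1\). The energy in the annulus
therefore converges to
\[
 \sum_{n\in\mathbb Z}4\pi|n|\tanh\Bigl(\frac{|n|}2\log\frac1\rho\Bigr)|\hat a_n|^2 ,
\]
which tends to zero as \(\rho\uparrow1\). The function \(u\) vanishes on
\(\{|z|\le\frac12\}\) and is \(1-o(1)\) on \(e(A)\). By (E2),
\begin{equation}\label{eq:bdry}
 \limsup_{\rho\uparrow1}\limsup_{r\uparrow1}d^r_{\rho e(-\theta)}(A)
 \le Ce^{-\pi/\En(\chi)}\le C'_\theta|A|^{c_\theta/2}.
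\end{equation}

\emph{Step 3 (passage to the centre).} The constants in \eqref{eq:bdry}, and
the neighbourhood of \(\xi_0\) in which it holds, can be taken uniform on a
subset of \(\Theta\) of positive outer measure. Use Lemma~\ref{lem:mean},
Fatou's lemma for the nonpositive integrands, and \eqref{eq:bdry} on this
subset. We obtain
\begin{equation}\label{eq:centre}
 \limsup_{r\uparrow1}d^r_0(A)\le C|A|^c
\end{equation}
for all short arcs near \(\xi_0\). The left side does not involve \(\psi\), so
by compactness \eqref{eq:centre} holds for all arcs.

Let \(G_r\) be the restriction of \(F^r_0\) to \(\{|w|\ge1\}\). By
\eqref{eq:centre} and the maximum principle, along a sequence \(r\uparrow1\)
the maps \(G_r\) converge uniformly to a map \(G\), holomorphic in \(\Ds\),
with H\"older boundary values. Since \(F_0^r(e(x))=G_r(e(\varphi_r(x)))\), the
functions \(F^r_0-1/z\) also converge uniformly on \(\overline\D\). The limit
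\(F\) of \(F^r_0\) is univalent in \(\D\), and \(F(e(x))=G(e(\varphi(x)))\). In
particular \(G\) is not constant on any arc.

\emph{Step 4 (injectivity).} Let \(\xi_1\ne\xi_0\). In Step~1 choose \(\chi\)
so that \(a=1\) on an arc \(A_0\ni\xi_0\) and \(a=0\) on an arc
\(A_1\ni\xi_1\). On \(\mathcal X_0\) use \(u_1^{(r)}\), continued harmonically
to \(\{|w|\ge1\}\). Its energy stays bounded, by Lemma~\ref{lem:reg}. By (E3),
the nondegenerate continua \(G(e(A_0))\) and \(G(e(A_1))\) are disjoint. So
\(G(S^1)\) is a Jordan curve, and by the argument principle \(G\) and \(F\) map
conformally onto its two sides. A M\"obius map sending \(G(\infty)\) to
\(\infty\) gives the required normalization. A holomorphic function with
H\"older boundary values is H\"older up to the boundary.
\end{proof}

We now verify the criterion for critical chaos. For a field \(\hh\) on the
upper half-plane \(\mathbb H\) of free boundary type, let \(\nu_\hh\) be its
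critical boundary measure. We use the following facts from \cite{HP}; see also
\cite{Powell}.
\begin{enumerate}
\item[(H1)] One has \(\nu_{\hh+u}=e^u\nu_\hh\) for smooth \(u\). Conformal maps
\(k\) transport these measures under the rule
\(\hh\mapsto\hh\circ k+2\log|k'|\).
\item[(H2)] For \(q\in\{1,2\}\), the \((2,q)\)-quantum wedge in its last exit
embedding is the sum of a radial part and an independent free-field lateral
part. On \(\{|z|>1\}\) it has the law of a free boundary field minus
\(q\log|z|\).
\item[(H3)] \cite[Theorem~1.2]{HP} An independent SLE\(_4\) cuts a
\((2,1)\)-wedge into two independent \((2,2)\)-wedges. Their boundary lengths
along the curve agree.
\end{enumerate}
We also use that this curve, parametrized by quantum length, is regular on
compact subintervals of \((0,\infty)\). This is Lemma~\ref{lem:sle}.

\begin{proposition}\label{prop:crit}
Almost surely \(\nu_{\rm c}/\nu_{\rm c}(\T)\) has a welding \((f_0,g_0)\) with
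\(g_0\) H\"older.
\end{proposition}
\begin{proof}
Let \(\hh_1,\hh_2\) be the two wedges of (H3), in their last exit embeddings.
For \(x>0\) put \(\ell_1(x)=\nu_{\hh_1}[0,x]\) and
\(\ell_2(x)=\nu_{\hh_2}[-x,0]\). The Riemann maps of the two sides of the curve
show that almost surely
\begin{equation}\label{eq:charts}
 \text{at every \(\xi>0\), both \(\ell_1\) and \(\ell_2\) have charts along a common regular curve.}
\end{equation}
Thus \eqref{eq:charts} holds on a Borel set of full measure for the pair
\((\ell_1,\ell_2)\).

Fix \(\varepsilon>0\). Let \(u\) be smooth, supported in
\(\{\varepsilon/2<|z|<\varepsilon\}\), with mean zero on each semicircle about
\(0\). Take it nonnegative and not identically zero on the negative axis. By
(H2) and the Cameron--Martin theorem, \(\hh_2+\tau u\) and \(\hh_2\) have
equivalent laws for each \(\tau\in\mathbb R\). By Fubini's theorem, almost
surely \eqref{eq:charts} holds for \((\hh_1,\hh_2+\tau u)\) for almost every
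\(\tau\). On \((\varepsilon,\infty)\) this change replaces \(\ell_2\) by
\(\ell_2+\theta(\tau)\), where
\[
 \theta(\tau)=\int_{-\varepsilon}^0(e^{\tau u}-1)\,d\nu_{\hh_2},\qquad
 \theta(0)=0,\qquad\theta'>0 .
\]
Hence \(\ell_1\) is twistable at every \(x\) with
\(\ell_1(x)>\ell_2(\varepsilon)\). Letting \(\varepsilon\downarrow0\) along a
sequence, it is almost surely twistable at every \(x>0\).

Modulo constants, \(\sqrt2X\) is the trace of the free boundary field on
\(\D\), and this field is conformally invariant. Map a proper closed arc of the
circle onto \([2,3]\) by a M\"obius map from \(\D\) to \(\mathbb H\). By (H1),
(H2) and the Cameron--Martin theorem, the image of \(\nu_{\rm c}\) on this arc
and the restriction of \(\nu_{\hh_1}\) to \([2,3]\), each normalized to mass
one, have equivalent laws. So the distribution function of \(\nu_{\rm c}\) is
almost surely twistable at every interior point of the arc. Two such arcs cover
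the circle, and Proposition~\ref{prop:twist} applies.
\end{proof}

\section{The extension of a subordinator}\label{sec:ext}

This section is deterministic. Fix \(0<\alpha<1\). Let \(t_i\) be distinct
nonzero points, dense in \(\T\), with masses \(m_i>0\) of finite sum
\(\sigma\). Extend them periodically to \(\mathbb R\). Let \(S\) be the
right-continuous pure jump function with these jumps and \(S(0)=0\), and let
\(L\) be its continuous inverse. The \emph{gaps} are
\(J_i=(S(t_i-),S(t_i))\). Their complement \(R\) is a closed null set.

We use two coordinate systems on \(\Ds\). In the source, \((t,s)\) with \(s>0\)
stands for \(e(t-is)\). In the target, \((\xi,y)\) with \(y>0\) stands for
\(e((\xi-iy)/\sigma)\), and we use the flat metric \(d\xi^2+dy^2\). Attach to
each gap a Euclidean disc \(\D_i\) of circumference \(m_i\), by arc length as
in Definition~\ref{def:weld}. The union of \(\Ds\), the open gaps and the open
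discs \(\D_i\) is a Riemann surface \(\mathcal N\).

\begin{lemma}[Extension]\label{lem:ext}
There is a homeomorphism \(\Psi:\Ds\to\mathcal N\) fixing \(\infty\), with the
following properties. The constants \(C\) depend only on \(\alpha\).
\begin{enumerate}
\item The map \(\Psi\) is quasiconformal on \(\{s>\varepsilon\}\) for each
\(\varepsilon>0\). For \(s<1\) its dilatation is almost everywhere at most
\(C(Y+1/Y)\), where
\[
 Y(t,s)=\sum_{t-s<t_i\le t+s}\min\bigl(m_is^{-1/\alpha},2\bigr).
\]
\item Let \(P\in\mathcal N\) be at distance \(d<1\) from \(R\), and let
\(\xi_0\in R\) be a nearest point. Then \((t,s)=\Psi^{-1}(P)\) satisfies
\[
 s\le Cd^\alpha,\qquad
 |t-L(\xi_0)|\le Cd^\alpha+\sup_{|\xi-\xi_0|\le d}|L(\xi)-L(\xi_0)| .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1 (replacing the discs by seams).} For \(\lambda=1,2\) consider the
tents
\[
 \Lambda^\lambda_i=\{(\xi,y):\xi\in\overline{J_i},\ 0\le y\le\lambda\dist(\xi,R)\}.
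\]
Remove each \(\Lambda_i^1\) from the half-plane, and glue its two sloping sides
at equal heights. This gives a piecewise flat surface \(\mathcal N_0\). It is
the set \(\{y>0,\ \dist(\xi,R)\le y\}\) with these identifications.

The surfaces \(\mathcal N_0\) and \(\mathcal N\) agree outside the larger tents
\(\Lambda_i^2\). Over \(J_i\), the first contains \(\Lambda_i^2\) with the
smaller tent removed and sewn up, and the second contains
\(\Lambda_i^2\cup\overline\D_i\). Identify the two ends of \(J_i\). Then both
pieces are closed topological discs with piecewise smooth flat metrics and
nonzero angles. They have the same boundary, namely the two sloping sides of
\(\Lambda_i^2\). So there is a bi-Lipschitz map between them which is the
identity on the boundary. These figures are similar for all \(i\), and one map,
rescaled, serves for every gap. We obtain a uniformly quasiconformal map
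\(\Psi_1:\mathcal N_0\to\mathcal N\).

\emph{Step 2 (coordinates on \(\mathcal N_0\)).} Let \(\chi(\xi,y)\) be the
signed length of \(\{\xi':\dist(\xi',R)\le y\}\) between \(0\) and \(\xi\). At
height \(y\), only the gaps with \(m_i>2y\) have a part removed. Let
\(n(\xi,y)\) be the signed number of removed parts between \(0\) and \(\xi\).
Then \((\chi,y)\) is a piecewise affine homeomorphism from \(\mathcal N_0\)
onto the half-plane, with
\[
 \partial_\xi\chi=1,\qquad\partial_y\chi=2n .
\]
Since \(R\) is null, \(G_y(t):=\chi(S(t),y)\) is the pure jump function with
jumps \(\min(m_i,2y)\) at the points \(t_i\).

\emph{Step 3 (the map).} Put \(y(s)=s^{1/\alpha}\) for \(s\le1\) and \(y(s)=s\)
for \(s\ge1\), so that \(y/s\le y'\le y/(\alpha s)\). Define
\[
 \Xi(t,s)=\frac1{2s}\int_{t-s}^{t+s}G_{y(s)}(u)\,du,\qquad
 \Delta(t,s)=G_{y(s)}(t+s)-G_{y(s)}(t-s).
\]
The function \(\Xi\) is locally Lipschitz. Its derivative \(\Xi_t=\Delta/2s\)
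is locally bounded below, because the \(t_i\) are dense. Let
\(\Psi_0(t,s)=(\xi,y(s))\) be the point of \(\mathcal N_0\) with
\(\chi(\xi,y(s))=\Xi(t,s)\). This is a locally bi-Lipschitz homeomorphism,
compatible with the periods \(1\) and \(\sigma\). Since \(\Xi\) lies strictly
between \(G_y(t-s)\) and \(G_y(t+s)\),
\begin{equation}\label{eq:window}
 S(t-s)\le\xi\le S(t+s),\qquad\text{hence}\qquad|t-L(\xi)|\le s .
\end{equation}
Differentiating \(\chi(\xi,y)=\Xi\) gives \(\xi_t=\Delta/2s\) and
\[
 \xi_s=\frac{G_y(t+s)+G_y(t-s)-2\Xi}{2s}
 +\frac{y'}{s}\int_{t-s}^{t+s}\bigl(n(S(u),y)-n(\xi,y)\bigr)\,du
\]
almost everywhere. The first term is at most \(\Delta/2s\) in absolute value.
By \eqref{eq:window}, the integrand is bounded by the number of jumps larger
than \(2y\) in \((t-s,t+s]\), which is at most \(\Delta/2y\). So
\(|\xi_s|\le C\Delta/s\). The dilatation of \(\Psi_0\) is therefore at most
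\[
 \frac{\xi_t^2+\xi_s^2+y'^2}{\xi_t\,y'}\le C\Bigl(\frac\Delta y+\frac y\Delta\Bigr).
\]
For \(s<1\) we have \(\Delta/y=Y\). For \(s\ge\varepsilon\) the ratio
\(\Delta/y\) is bounded above and below, since \(\Delta\asymp s\) for
\(s\ge1\). Thus \(\Psi=\Psi_1\circ\Psi_0\) satisfies (i).

If \(P\) lies outside the larger tents and the discs, then \(P=(\xi,y)\) with
\(y\le d\) and \(|\xi-\xi_0|\le d\), and (ii) follows from \eqref{eq:window}.
Otherwise \(P\in\Lambda_i^2\cup\overline\D_i\) for some \(i\), and \(\xi_0\) is
an end of \(J_i\). Then \(\Psi_1^{-1}(P)\) lies over \(J_i\), where
\(L=L(\xi_0)\), at height at most \(Cd\). Again \eqref{eq:window} gives (ii).
\end{proof}

\section{Subordination preserves weldability}\label{sec:sub}

Let \(\nu_0\), \(f_0\), \(g_0\) be as in Theorem~\ref{thm:sub}. Let \(\varphi\)
be the distribution function of \(\nu_0\), and put \(\Gamma_0=g_0(S^1)\). For
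the atoms in \eqref{eq:sub} put \(t_i=\varphi(x_i)\) and \(v_i=m_i^\alpha\).
The points \((t_i,v_i)\) form a Poisson process of intensity \(dt\,v^{-2}dv\).
In the notation of Section~\ref{sec:ext}, the distribution function of \(\nu\)
is \(S\circ\varphi/\sigma\).

Let \(\mu\) be the Beltrami coefficient of \(\Psi\circ g_0^{-1}\) on
\(g_0(\Ds)\), extended by zero, and put \(K=(1+|\mu|)/(1-|\mu|)\). The function
\(K\) is locally bounded off \(\Gamma_0\). For \(z\in\Gamma_0\) put
\[
 A_k(z)=\{2^{-k-1}\le|w-z|<2^{-k}\},\qquad
 K_k(z)=\int_{A_k(z)}\frac{K(w)}{|w-z|^2}\,d^2w .
\]
Fix \(k_0\ge2\) such that \(2^{-k_0}\) is less than the distance from
\(\Gamma_0\) to \(g_0(\{s\ge\frac14\})\).

\begin{lemma}[Good annuli]\label{lem:annuli}
There is \(M<\infty\) such that, for all large \(n\) and every
\(z\in\Gamma_0\), with probability at least \(1-8^{-n}\) we have
\(K_k(z)\le M\) for at least \(n/2\) of the integers \(k\in(k_0,n]\).
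\end{lemma}
\begin{proof}
A \emph{box} of level \(j\ge3\) is a set \(Q=I\times[2^{-j},2^{-j+1})\) in the
coordinates \((t,s)\), where \(I\) is a dyadic interval of length \(2^{-j}\).
Let \(5I\) be the concentric interval five times as long, and put
\(\kappa(u)=\min(u^{1/\alpha},2)\). On \(Q\) the window \((t-s,t+s]\) contains
the interior of \(I\) and lies in \(5I\). By Lemma~\ref{lem:ext}(i), on
\(g_0(Q)\) we have
\begin{equation}\label{eq:KQ}
 K\le C\,(Y_Q+1/Y_Q'),\qquad
 Y_Q=\sum_{t_i\in5I}\kappa(2^jv_i),\qquad Y'_Q=\sum_{t_i\in I}\kappa(2^jv_i).
\end{equation}
Define the deterministic weights
\[
 w_k(Q)=\int_{g_0(Q)\cap A_k(z)}\frac{d^2w}{|w-z|^2},\qquad
 w(Q)=\sum_{k_0<k\le n}w_k(Q).
\]
The sets \(g_0(Q)\) are disjoint, so \(\sum_Qw_k(Q)\le2\pi\log2\). By
\eqref{eq:KQ},
\begin{equation}\label{eq:Kk}
 K_k(z)\le C+C\sum_Qw_k(Q)Y_Q+C\sum_Qw_k(Q)/Y'_Q\qquad(k>k_0).
\end{equation}

\emph{Step 1 (packing).} The map \(g_0\) omits \(z\). By Koebe's one-quarter
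theorem, the gradient of \(\log|g_0-z|\) in the coordinates \((t,s)\) is at
most \(4/s\) for \(s\le\frac14\). This has two consequences. First, there is an
absolute constant \(q\) such that the indices \(k\) with \(w_k(Q)\ne0\) lie
among \(q\) consecutive integers. Second, let \(I\) have level \(j\). On the
union of the boxes of level \(j+l\) over \(5I\), the function \(\log|g_0-z|\)
oscillates by at most \(C(l+1)\). These boxes meet at most \(C(l+1)\) annuli,
so their total weight is at most \(C(l+1)\).

Let \(a_j(t)\) be the sum of \(w(Q)\) over the boxes of level \(j\) with
\(t\in5I\), and put \(T_j=\sum_{j'\ge j}a_{j'}\). The function \(a_j\) is
constant on dyadic intervals of level \(j\). For such an interval \(I\),
\[
 \frac1{|I|}\int_IT_j\,dt\le C\sum_{l\ge0}(l+1)2^{-l}=:C_1 .
\]
In particular \(a_j\le C_1\). Now use
\(T_j^p\le p!\sum_{j\le j_1\le\dots\le j_p}a_{j_1}\cdots a_{j_p}\) and condition
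successively on the dyadic filtration, as in Khas'minskii's lemma. The mean of
\(T_j^p\) on \(I\) is at most \(p!\,C_1^p\). Hence
\begin{equation}\label{eq:JN}
 \frac1{|I|}\int_Ie^{2\lambda T_j}dt\le2\qquad(0<\lambda\le1/(4C_1)).
\end{equation}

\emph{Step 2 (too many atoms).} We have
\[
 \sum_Qw(Q)Y_Q=\sum_iH(t_i,v_i),\qquad H(t,v)=\sum_ja_j(t)\kappa(2^jv).
\]
For every \(j\), splitting this sum at level \(j\) gives
\(H(t,v)\le C_2\log(2+2^jv)+2T_j(t)\). Fix \(\lambda\) as in \eqref{eq:JN} with
\(C_2\lambda<1\). By the exponential formula for Poisson processes and the
inequality \(e^x-1\le xe^x\),
\begin{align*}
 \log\E\exp\Bigl(\lambda\sum_iH(t_i,v_i)\Bigr)
 &\le\lambda\iint He^{\lambda H}\,dt\,\frac{dv}{v^2}\\
 &\le\lambda\sum_j2^j\int_\T a_je^{2\lambda T_j}dt
   \int_0^\infty\kappa(u)(2+u)^{C_2\lambda}\frac{du}{u^2}.
\end{align*}
The last integral converges at \(0\) because \(\alpha<1\), and at \(\infty\)
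because \(C_2\lambda<1\). By \eqref{eq:JN} the right side is at most
\(C\sum_j2^j\int a_j=5C\sum_Qw(Q)\le C'n\). So for \(M_1\) large,
\(\sum_Qw(Q)Y_Q\le M_1n\) except with probability \(16^{-n}\). On this event at
most \(n/8\) indices \(k\) have \(\sum_Qw_k(Q)Y_Q>8M_1\).

\emph{Step 3 (too few atoms).} We distribute the atoms among the boxes so as to
gain independence. Give each atom an independent label \(d\ge0\), with
probabilities \(p_d=1/((d+1)(d+2))\). If \(2^{-l-1}\le v_i<2^{-l}\) and
\(l-d\ge3\), assign the atom to the box of level \(l-d\) with \(t_i\in I\). The
number of atoms with label \(d\) assigned to a given box is Poisson with mean
\(2^dp_d\). These numbers are independent for different boxes and labels. Let
\(d_Q\) be the smallest label assigned to \(Q\). Then
\[
 1/Y'_Q\le Z_Q:=2^{(d_Q+1)/\alpha},\qquad\Prob(d_Q>d)\le\exp(-2^dp_d).
\]
So the \(Z_Q\) are independent and identically distributed, with finite mean.

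The sums \(V_k=\sum_Qw_k(Q)Z_Q\) have bounded means. By Step~1 they are
independent when \(k\) runs through a residue class modulo \(q\). By Markov's
inequality and a union bound, for \(M_2>C\),
\[
 \Prob\bigl(\#\{k\in(k_0,n]:V_k>M_2\}\ge n/4\bigr)\le q\,2^n(C/M_2)^{n/(4q)} .
\]
For \(M_2\) large this is at most \(16^{-n}\). Together with Step~2 and
\eqref{eq:Kk}, this leaves at least \(n-k_0-3n/8\ge n/2\) good indices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
\emph{Step 1 (equicontinuity).} Choose a \(2^{-n-2}\)-net of \(\Gamma_0\) with
at most \(C4^n\) points. By the Borel--Cantelli lemma, almost surely the event
of Lemma~\ref{lem:annuli} holds at every point of this net, for all large
\(n\). Fix such a sample.

Let \(W_N\) be the quasiconformal map of \(\Ch\) that fixes \(0,1,\infty\) and
has coefficient \(\mu\) on \(g_0(\{s>1/N\})\) and zero elsewhere. Testing with
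\(\log|w-z|\) shows that \(W_N(A_k(z))\) has modulus at least \(c/K_k(z)\). The
moduli of disjoint nested rings are superadditive. So for \(z\) in the net, the
image of \(\{2^{-n-1}<|w-z|<2^{-k_0}\}\) has modulus at least \(cn\). Its outer
complementary component contains two of the points \(0,1,\infty\). By (E4), in
the spherical metric,
\begin{equation}\label{eq:Whold}
 \diam W_N(B(z,2^{-n-2}))\le Ce^{-cn}\qquad(z\in\Gamma_0,\ n\ \text{large}),
\end{equation}
uniformly in \(N\). Around a point off \(\Gamma_0\) the function \(K\) is
bounded, and the same argument applies. So a subsequence of \((W_N)\) converges
uniformly to a continuous map \(W\).

\emph{Step 2 (injectivity).} Suppose that \(W(z)=W(z')\) with \(z\ne z'\). By
Step~1 there is a small ring around \(z\), separating a disc \(B\) containing
\(z\) in its interior from \(z'\) and from two of \(0,1,\infty\), whose images
have moduli bounded below. By (E3), \(\diam W_N(B)\to0\), so \(W\) is constant
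near \(z\). Thus a fibre of \(W\) with more than one point is open and closed,
which contradicts the normalization. Hence \(W\) is a homeomorphism. By the
convergence theorem for quasiconformal maps \cite{LV}, it is locally
quasiconformal off \(\Gamma_0\), with coefficient \(\mu\). By
\eqref{eq:Whold}, \(|W(w)-W(z)|\le C|w-z|^c\) for \(z\in\Gamma_0\) and \(w\)
near \(z\).

\emph{Step 3 (the welding).} The maps \(f=W\circ f_0\) on \(\D\) and
\(F=W\circ g_0\circ\Psi^{-1}\) on \(\mathcal N\) are conformal. Their images
are the two sides of the Jordan curve \(W(\Gamma_0)\). By
Lemma~\ref{lem:ext}(ii), \(F\) extends continuously to \(\overline{\Ds}\) and
to each \(\overline\D_i\), and
\[
 F(\xi)=W\bigl(g_0(e(L(\xi)))\bigr)=f\bigl(e(\varphi^{-1}(L(\xi)))\bigr)\qquad(\xi\in R).
\]
Let \(g\) and \(b_i\) be the restrictions of \(F\). The identifications are
exactly those of Definition~\ref{def:weld}, and an affine map gives the
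normalization.

\emph{Step 4 (H\"older continuity).} A dyadic interval of length \(2^{-j}\)
contains no atom with \(v_i>4^{-j}\) with probability \(\exp(-2^j)\). By the
Borel--Cantelli lemma, \(L\) is almost surely H\"older of order \(\alpha/2\).
Suppose that \(g_0\) is H\"older. Let \(P=(\xi,y)\) be at a small distance
\(d\ge y\) from \(R\), with nearest point \(\xi_0\). Lemma~\ref{lem:ext}(ii)
and Step~2 give \(|g(P)-g(\xi_0)|\le Cd^c\), where we may take \(c<1\).

The flat disc of radius \(d/2\) about \(P\) meets the line \(y=0\) at most
inside one gap. Its part below that line embeds conformally in the
corresponding disc \(\D_i\), by the exponential coordinate that defines the
gluing. So \(g\) continues to a univalent function on the flat disc, and this
function omits \(g(\xi_0)\). Koebe's theorem gives
\(|g'(P)|\le Cd^{c-1}\le Cy^{c-1}\). For \(d\) bounded below, the same
continuation shows that \(g'\) is bounded. Hence \(g\) is H\"older.
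\end{proof}

\section{Uniqueness and the limit of Jordan curves}\label{sec:limit}

This section is again deterministic. Let \(\nu\) have a welding
\((f,g,(b_i))\) with \(g\) H\"older, and let \(h\) be its distribution
function. Put \(J_i=(h(x_i-),h(x_i))\) and \(p_i=f(e(x_i))=b_i(1)\). We use two
published facts about the boundary of a simply connected domain with a H\"older
continuous Riemann map. It is conformally removable \cite{JS}, and its upper
Minkowski dimension is less than two \cite{JM,KR}.

\begin{proposition}\label{prop:unique}
The welding of \(\nu\) is unique.
\end{proposition}
\begin{proof}
A second welding makes the same identifications, so the two differ by a
bijection \(H\) of \(\Ch\). This bijection is continuous on
\(f(\overline\D)\), on \(g(\overline{\Ds})\) and on each bubble. In both
weldings the bubbles meet the welding curve, and their diameters tend to zero,
by the maximum principle and the continuity of the exterior map. So \(H\) is a
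homeomorphism. It is conformal off \(\Gamma=\partial g(\Ds)\), hence M\"obius,
and the normalization at \(\infty\) makes it the identity.
\end{proof}

\begin{lemma}\label{lem:pvar}
The function \(g\circ e\) is regular on \(\T\).
\end{lemma}
\begin{proof}
Let \(Q\) run over the boxes of Section~\ref{sec:sub}, and put
\(d_Q=\diam g(Q)\). By Koebe's theorems, the disjoint sets \(g(Q)\) contain
discs of radius \(cd_Q\) and lie within \(Cd_Q\) of \(\Gamma\). The bound on
the Minkowski dimension gives \(\sum_Qd_Q^{p}<\infty\) for some \(p<2\).

For a short arc \(A=[\xi,\xi']\), let \(d(A)\) be the largest \(d_Q\) with
\(I\subset A\). Join the two ends by the path that goes radially to height
about \(|A|\), then across, and then back. At each level this path stays within
bounded hyperbolic distance of two boxes with \(I\subset A\). Since
\(d_Q\le C2^{-cj}\) at level \(j\),
\[
 |g(e(\xi))-g(e(\xi'))|\le C\sum_j\min\bigl(d(A),2^{-cj}\bigr)
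 \le Cd(A)\log\bigl(2+1/d(A)\bigr).
\]
For arcs with disjoint interiors the maximizing boxes are distinct. So the
\(p'\)-variation is finite for every \(p'>p\).
\end{proof}

\begin{proposition}\label{prop:limit}
If \((f_r,g_r)\) is the welding of \(\nu*\Pk_r\), then \(g_r\to g\) uniformly
on \(S^1\).
\end{proposition}
\begin{proof}
Let \(\mathcal Y_r\) be the sphere obtained by gluing \(\overline\D\) to
\(\overline{\Ds}\) along \(h_r\). Let \(F_r:\mathcal Y_r\to\Ch\) be the map
\((f_r,g_r)\). The normalization \(h_r(0)=0\) would only rotate \(\Ds\) by an
angle tending to zero, so we ignore it.

\emph{Step 1 (transplanting functions).} The Poisson integral of a point mass
is the boundary derivative of a M\"obius map. Accordingly, let \(M_{i,r}\) be
the automorphism of \(\D\) with
\[
 M_{i,r}(e(x))=e(s_{i,r}(x)),\qquad s_{i,r}(x)=\int_{x_i-1/2}^x\Pk_r(u-x_i)\,du .
\]
Let \(v\) be a Lipschitz function on \(\mathbb C\), and fix \(N\). On
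\(\overline\D\) define
\[
 u=(v\circ f)^{(r)}+\sum_{i\le N}\bigl(v\circ b_i\circ M_{i,r}-v(p_i)\bigr).
\]
Let \(a_{r,N}=u\circ e\circ h_r^{-1}\) be its trace in the coordinate of
\(\partial\Ds\). On \(\overline{\Ds}\) put \(u=v\circ g+H\), where \(H\) is the
bounded harmonic function with boundary values \(a_{r,N}-v\circ g\circ e\).
Then \(u\) is continuous on \(\mathcal Y_r\), apart from a possible pole at
\(\infty\). We claim that
\begin{equation}\label{eq:Hsmall}
 \lim_{N\to\infty}\limsup_{r\uparrow1}\bigl(\|H\|_\infty+\En(H)\bigr)=0 .
\end{equation}

Let \(\gamma_N\) equal \(p_i\) on the gaps \(J_i\) with \(i>N\), and
\(g\circ e\) elsewhere. Each increment of \(\gamma_N\) is an increment of
\(g\circ e\) over a subinterval. So by Lemmas~\ref{lem:pvar}
and~\ref{lem:reg}(i), \(v\circ\gamma_N\to v\circ g\circ e\) uniformly and in
\(H^{1/2}\).

For fixed \(N\), the functions \(a_{r,N}\) are uniformly regular. For the first
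term of \(u\) this is Lemma~\ref{lem:reg}(ii). For the others it follows from
Lemma~\ref{lem:pvar} and the inequality \(\nu\{x_i\}s_{i,r}'\le h_r'\).
Moreover, \(h_r-\nu\{x_i\}s_{i,r}\) is the Poisson integral of a function that
is continuous at \(x_i\), with value \(h(x_i-)\) there. Therefore
\(b_i\circ M_{i,r}\circ e\circ h_r^{-1}\) converges uniformly to the function
equal to \(g\circ e\) on \(J_i\) and to \(p_i\) elsewhere. With
Lemma~\ref{lem:reg}(ii) this gives \(a_{r,N}\to v\circ\gamma_N\) uniformly, and
hence in \(H^{1/2}\). This proves \eqref{eq:Hsmall}.

\emph{Step 2 (identification of the limit).} Take \(v(z)=z\). Then \(u\) is
holomorphic on \(\D\). The function \(u-F_r\) is continuous and has finite
energy on the closed surface \(\mathcal Y_r\). By Stokes' theorem,
\[
 \int|\partial(u-F_r)|^2=\int|\bar\partial(u-F_r)|^2=\int_{\Ds}|\bar\partial H|^2 .
\]
On \(\Ds\) we have \(u-F_r=g-g_r+H\), so
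\(\|g'-g_r'\|_{L^2(\Ds)}^2\le C\En(H)\). By \eqref{eq:Hsmall} and the
normalization, \(g_r\to g\) locally uniformly on \(\Ds\).

\emph{Step 3 (equicontinuity).} Let \(\delta_0\) be the distance from
\(\Gamma\) to \(g(\{|w|\ge2\})\). Let \(A\) be a short arc and
\(\delta=\diam g(e(A))\). Take for \(v\) the logarithmic cutoff between the
radii \(\delta\) and \(\delta_0\) about a point of \(g(e(A))\), so that
\(\En(v)=2\pi/\log(\delta_0/\delta)\).

As \(r\uparrow1\), the function \((v\circ f)^{(r)}\) converges to \(v\circ f\)
in energy. The energies of the other terms of \(u\) on \(\D\) concentrate at
the distinct points \(e(x_i)\). The cross terms thus vanish in the limit. By
\eqref{eq:Hsmall} and conformal invariance,
\(\limsup_N\limsup_r\En(u)\le\En(v)\). Up to the error \(\|H\|_\infty\), the
function \(u\) equals \(1\) on \(e(A)\) and \(0\) on \(\{|w|\ge2\}\). By (E1)
and (E2),
\[
 \limsup_{r\uparrow1}\diam g_r(e(A))\le C\delta/\delta_0 .
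\]
So every sequence \(r\uparrow1\) has a subsequence along which \(g_r\)
converges uniformly on \(S^1\). By Step~2 the limit is \(g\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:dual}]
Condition on \(\nu_{\rm c}\). By Proposition~\ref{prop:crit} and
Theorem~\ref{thm:sub}, \(\nu_\beta\) has a welding with \(g\) H\"older. Part
(i) follows from Proposition~\ref{prop:unique} and the two facts quoted before
it. Part (ii) follows from Definition~\ref{def:weld}, since the atoms are
dense. Part (iii) is Proposition~\ref{prop:limit}.

For the corollary, replace Proposition~\ref{prop:crit} by the main theorem of
\cite{AJKS}. It gives, for \(\beta<\sqrt2\), a welding whose Riemann map on the
side carrying arc length is H\"older.
\end{proof}

\appendix
\section{Regularity of SLE\(_4\) in quantum length}\label{app:sle}

Let \(\eta\) be a chordal SLE\(_4\) in \(\mathbb H\), and let \(\mathfrak m\)
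be its \(\frac32\)-dimensional Minkowski content. On compact subarcs of
\(\eta\cap\mathbb H\) we use the following results.
\begin{enumerate}
\item[(S1)] Almost surely
\(\iint|z-z'|^{-1}\mathfrak m(dz)\mathfrak m(dz')<\infty\). This follows from
the two-point estimate of Lawler and Rezaei \cite{LR}.
\item[(S2)] Parametrized by \(\mathfrak m\), the curve is H\"older of every
order less than \(\frac23\) \cite{Zhan}.
\item[(S3)] For an independent free boundary field \(\hh\), the critical
quantum length of \(\eta\) is a constant multiple of the multiplicative chaos
\(e^{\hh}\mathfrak m\) \cite[Theorem~1.2]{PS}; see also \cite{HP}.
\end{enumerate}

\begin{lemma}\label{lem:sle}
The curve in {\rm(H3)}, parametrized by quantum length, is almost surely
regular on compact subintervals of \((0,\infty)\).
\end{lemma}
\begin{proof}
By (S2), compact subarcs have finite \(p\)-variation for \(p>\frac32\), in any
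parametrization. It remains to prove H\"older continuity.

First let \(\hh\) be a free boundary field. Condition on \(\eta\) and fix a
compact subarc. Let \(A\) be a piece of it with \(\mathfrak m(A)=\delta\). Let
\(M\) be the integral over \(A\), against \(\mathfrak m\), of the Wick
exponential of a circle average of \(\hh\). Then \(\E M=\delta\), and
\(\E M^2\le C\) by (S1), uniformly in the radius of the circles.

We need a polynomial lower tail for \(M\). Such bounds are proved in
\cite{GHSS}; here is a short argument, following the use of Ehrhard's
inequality in \cite{PV}. The functional \(\log M\) is convex in \(\hh\). If
\(\Phi\) is the normal distribution function, Ehrhard's inequality shows that
\(q(t)=\Phi^{-1}(\Prob(\log M\le t))\) is concave. Put \(l=\log(1/\delta)\).
For small \(\delta\), the Paley--Zygmund and Markov inequalities give
\(\Prob(M>\delta/2)\ge\delta^3\) and \(\Prob(M>\delta^{-11})\le\delta^{12}\).
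Hence
\[
 q(-l-\log2)\le\sqrt{6l},\qquad q(11l)\ge\sqrt{22l}.
\]
By concavity,
\[
 q(-31l-\log2)\le\sqrt{6l}-\tfrac{30}{13}\bigl(\sqrt{22}-\sqrt6\bigr)\sqrt l\le-\sqrt{6l},
\]
and so \(\Prob(M\le\delta^{31}/2)\le\delta^3\). Let the radius tend to zero and
use (S3). The piece \(A\) has quantum length at least \(\delta^{32}\), except
with probability \(\delta^3\).

Cut the subarc into \(O(2^j)\) pieces of content \(2^{-j}\) and apply the
Borel--Cantelli lemma. Almost surely the content of every piece is at most a
constant times its quantum length to the power \(1/32\). With (S2), this is
H\"older continuity in quantum length.

Finally consider the \((2,1)\)-wedge. By (H1) and (H2), the conclusion holds
for the subarcs in \(\{|z|>1\}\). Since \(\eta\) is transient, there is a
smallest finite \(T\ge0\) such that the curve is locally regular on
\((T,\infty)\). Adding a constant to the field preserves the law of the
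curve-decorated wedge as a quantum surface, and multiplies \(T\) by a constant.
So the law of \(T\) is scale invariant, and \(T=0\) almost surely.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} L.~Ahlfors and L.~Bers, Riemann's mapping theorem for variable
metrics, \emph{Ann. of Math.} 72 (1960).
\bibitem{AJKS} K.~Astala, P.~Jones, A.~Kupiainen and E.~Saksman, Random
conformal weldings, \emph{Acta Math.} 207 (2011).
\bibitem{Baernstein} A.~Baernstein II, Univalence and bounded mean oscillation,
\emph{Michigan Math. J.} 23 (1976).
\bibitem{BJRV} J.~Barral, X.~Jin, R.~Rhodes and V.~Vargas, Gaussian
multiplicative chaos and KPZ duality, \emph{Comm. Math. Phys.} 323 (2013).
\bibitem{BH} F.~Bertacco and M.~Hairer, Uniqueness of supercritical Gaussian
multiplicative chaos, arXiv:2504.07552.
\bibitem{BK} I.~Binder and T.~Kojar, Inverse of the Gaussian multiplicative
chaos: Lehto welding of independent quantum disks, arXiv:2311.18163.
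\bibitem{BG} X.~Buff and N.~Goncharuk, Complex rotation numbers,
\emph{J. Mod. Dyn.} 9 (2015).
\bibitem{CHY} G.~Cho, V.~O.~Healey and J.~Yum, Relative entropy and K\"ahler
geometry of SLE weldings, arXiv:2611.35216.
\bibitem{DMS} B.~Duplantier, J.~Miller and S.~Sheffield, Liouville quantum
gravity as a mating of trees, \emph{Ast\'erisque} 427 (2021).
\bibitem{DRSV} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas, Critical
Gaussian multiplicative chaos: convergence of the derivative martingale,
\emph{Ann. Probab.} 42 (2014).
\bibitem{GHSS} C.~Garban, N.~Holden, A.~Sep\'ulveda and X.~Sun, Negative
moments for Gaussian multiplicative chaos on fractal sets,
\emph{Electron. Commun. Probab.} 23 (2018).
\bibitem{Herman} M.~Herman, Une m\'ethode pour minorer les exposants de
Lyapounov, \emph{Comment. Math. Helv.} 58 (1983).
\bibitem{HP} N.~Holden and E.~Powell, Conformal welding for critical Liouville
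quantum gravity, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).
\bibitem{JM} P.~Jones and N.~Makarov, Density properties of harmonic measure,
\emph{Ann. of Math.} 142 (1995).
\bibitem{JS} P.~Jones and S.~Smirnov, Removability theorems for Sobolev
functions and quasiconformal maps, \emph{Ark. Mat.} 38 (2000).
\bibitem{KR} P.~Koskela and S.~Rohde, Hausdorff dimension and mean porosity,
\emph{Math. Ann.} 309 (1997).
\bibitem{KMS} A.~Kupiainen, M.~McAuley and E.~Saksman, Conformal welding of
independent Gaussian multiplicative chaos measures, preprint, 2023.
\bibitem{LR} G.~Lawler and M.~Rezaei, Minkowski content and natural
parameterization for the Schramm--Loewner evolution, \emph{Ann. Probab.} 43
(2015).
\bibitem{LV} O.~Lehto and K.~Virtanen, \emph{Quasiconformal Mappings in the
Plane}, Springer, 1973.
\bibitem{MRV} T.~Madaule, R.~Rhodes and V.~Vargas, Glassy phase and freezing of
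log-correlated Gaussian potentials, \emph{Ann. Appl. Probab.} 26 (2016).
\bibitem{PV} G.~Paouris and P.~Valettas, A Gaussian small deviation inequality
for convex functions, \emph{Ann. Probab.} 46 (2018).
\bibitem{Pommerenke} Ch.~Pommerenke, \emph{Boundary Behaviour of Conformal
Maps}, Springer, 1992.
\bibitem{Powell} E.~Powell, Critical Gaussian multiplicative chaos: a review,
arXiv:2006.13767.
\bibitem{PS} E.~Powell and A.~Sep\'ulveda, An elementary approach to quantum
length of SLE, arXiv:2403.03902.
\bibitem{Sheffield} S.~Sheffield, Conformal weldings of random surfaces: SLE
and the quantum gravity zipper, \emph{Ann. Probab.} 44 (2016).
\bibitem{Tecu} N.~Tecu, Random conformal weldings at criticality,
arXiv:1205.3189.
\bibitem{Zhan} D.~Zhan, Optimal H\"older continuity and dimension properties
for SLE with Minkowski content parametrization, arXiv:1706.05603.
\end{thebibliography}
\end{document}
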